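\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mom}[1]{\langle #1\rangle}

\title[One entropy suffices exactly down to $L^{2+\sqrt3}$]{One entropy suffices for Burgers' equation exactly down to $L^{2+\sqrt3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ satisfy, in the sense of distributions,
\[
u_t+(u^2/2)_x=0,\qquad (u^2/2)_t+(u^3/3)_x\le0 .
\]
We prove that $u$ is an entropy solution as soon as $u\in L^{2+\sqrt3}_{loc}$. De Lellis, Otto and Westdickenberg proved this in 2004 for $u\in L^4_{loc}$. Our exponent is optimal, since uniqueness fails in weak $L^{2+\sqrt3}$. The proof follows a chain of obstacle problems with a monotone quantity calibrated on a staircase laminate.
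\end{abstract}

\maketitle

\section{Introduction}

Weak solutions of Burgers' equation
\begin{equation}\label{eq:burgers}
u_t+(u^2/2)_x=0
\end{equation}
are not determined by their initial data. In Kruzhkov's theory \cite{K70} uniqueness is restored by admitting only \emph{entropy solutions}. These satisfy $\eta(u)_t+q(u)_x\le0$ for every convex $\eta$, where $q'(v)=v\eta'(v)$. The choice $\eta(v)=v^2/2$ gives the energy inequality
\begin{equation}\label{eq:energy}
(u^2/2)_t+(u^3/3)_x\le0 .
\end{equation}
In 1989 Kruzhkov asked whether a single strictly convex entropy is already enough, see \cite[Section 1]{CC}. The question matters because a system of conservation laws typically has no more than one. For bounded solutions the answer is yes, by a theorem of Panov \cite{P94}; see \cite{DOW04,KV19} for other proofs. Boundedness, however, is not needed to state \eqref{eq:burgers} and \eqref{eq:energy}, which make sense for $u\in L^3_{loc}$. For unbounded solutions the following is known, see \cite{DOW04} or \cite[Theorem 2.4]{CC}.

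\begin{theorem}[De Lellis--Otto--Westdickenberg]\label{th:dow}
Let $\Omega\subset\R^2$ be open and let $u\in L^4_{loc}(\Omega)$ satisfy \eqref{eq:burgers} and \eqref{eq:energy} in $\Omega$. Then every local potential $h$ with $h_x=u$, $h_t=-u^2/2$ is a viscosity solution of $h_t+h_x^2/2=0$, and $u$ is an entropy solution.
\end{theorem}

The exponent $4$ makes the div-curl product $u\cdot\frac{u^3}3-\frac{u^2}2\cdot\frac{u^2}2$ of compensated compactness \cite{T79} integrable. Cao and Chen \cite{CC} extended Theorem~\ref{th:dow} to general convex fluxes and entropies, again assuming that this product is integrable. These results leave open the range below the duality exponent.

\begin{question}\label{q}
For which $r\in[3,4)$ does the energy inequality single out the entropy solutions among the weak solutions in $L^r_{loc}$?
\end{question}

We show that it does so if and only if $r\ge p$, where throughout the paper
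\[
p:=2+\sqrt3=3.732\ldots
\]
Our main result is the positive statement, including the endpoint. It comes from a regularity theorem which needs no sign for the energy production.

\begin{theorem}\label{th:main}
Let $\Omega\subset\R^2$ be open and let $u$ be a weak solution of \eqref{eq:burgers} in $\Omega$ with
\begin{equation}\label{eq:tail}
\lim_{\lambda\to\infty}\lambda^p\,\big|\{|u|>\lambda\}\cap\Omega'\big|=0\qquad\text{for every }\Omega'\Subset\Omega .
\end{equation}
If $(u^2/2)_t+(u^3/3)_x$ is a signed Radon measure in $\Omega$, then $u\in L^4_{loc}(\Omega)$. In particular, if \eqref{eq:energy} holds then $u$ is an entropy solution.
\end{theorem}

Every $u\in L^p_{loc}$ satisfies \eqref{eq:tail}, and \eqref{eq:tail} implies $u\in L^r_{loc}$ for all $r<p$. For the Cauchy problem we obtain uniqueness.

\begin{corollary}\label{co:cauchy}
Let $0<T<\infty$ and let $u$ be a weak solution of \eqref{eq:burgers} in $\R\times(0,T)$ with initial datum $u_0\in L^\infty(\R)$. If \eqref{eq:energy} holds in $\R\times(0,T)$ and $\lambda^p|\{|u|>\lambda\}|\to0$ as $\lambda\to\infty$, then $u$ is Kruzhkov's solution.
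\end{corollary}

In both statements it is not enough that $\lambda^p|\{|u|>\lambda\}|$ stays bounded.

\begin{theorem}\label{th:sharp}
Let $0<T<\infty$. There is a weak solution $u$ of \eqref{eq:burgers} in $\R\times(0,T)$ with initial datum $-\operatorname{sgn}x$ which satisfies \eqref{eq:energy} with equality and
\[
\sup_{\lambda\ge1}\lambda^p|\{|u|>\lambda\}|<\infty,
\]
but $u\notin L^4_{loc}$. In particular $u$ is not Kruzhkov's solution, which is the stationary shock.
\end{theorem}

The exponent $p$ comes from a staircase laminate. Such laminates were introduced by Faraco \cite{F03}, see also \cite{AFS08,KMSX}. They show that regularity \cite{CT} and a priori estimates \cite{S24} for the $p$-Laplace equation can fail below the duality exponent. A laminate only bounds the critical exponent from below. To prove Theorem~\ref{th:main} we have to show that no microstructure of any kind does better than ours.

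For this we truncate the solution by an obstacle problem. Decompositions of this type go back to Brezis and Strauss \cite{BS73}. They are behind the recent dimension-free weak type bound for the Riesz transform \cite{OSS} and the proof of Iwaniec's conjecture on the Beurling--Ahlfors transform \cite{A26}; see the account in \cite{BSD}. The difficulty here is that the rank-one directions of our staircase turn from one step to the next, so each height needs its own elliptic operator. We therefore lower the height in small steps, each time truncating the previous truncation. The main point is an explicit quantity which is monotone along this process.

\subsection*{Outline}
Section~\ref{s:obstacle} describes one truncation step, and Section~\ref{s:monotone} constructs the monotone quantity. Theorem~\ref{th:main} and Corollary~\ref{co:cauchy} are proved in Section~\ref{s:proof}. The laminate is built in Section~\ref{s:laminate} and gives Theorem~\ref{th:sharp} in Section~\ref{s:sharp}. We write $\lesssim$ for an inequality up to an absolute constant.

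\section{Closed fields and an obstacle problem}\label{s:obstacle}

For $X=(X_1,X_2,X_3,X_4)\in\R^4$ and $v\in\R$ set
\begin{gather*}
D(X):=X_2X_3-X_1X_4,\qquad [X]:=|X_1|+|X_2|^{1/2}+|X_3|^{1/2}+|X_4|^{1/3},\\
K(v):=(v,\,v^2/2,\,v^2/2,\,v^3/3).
\end{gather*}
Then $D(K(v))=-v^4/12$. We call a locally integrable field $X(x,t)$ \emph{closed} if
\[
\partial_tX_1+\partial_xX_2=0,\qquad \partial_tX_3+\partial_xX_4=0 .
\]
So $K(u)$ is closed exactly when $u$ solves \eqref{eq:burgers} and has equality in \eqref{eq:energy}.

Given $c>0$ we use the linear coordinates
\[
z=\frac{X_2+X_3}2,\quad d=\frac{X_2-X_3}2,\quad g=\frac{c^{-1}X_4-cX_1}2,\quad w=\frac{c^{-1}X_4+cX_1}2,
\]
in which
\begin{equation}\label{eq:D}
D=z^2+g^2-d^2-w^2 .
\end{equation}
We fix the constants
\begin{equation}\label{eq:const}
\begin{gathered}
\delta:=4-p=\frac1p,\qquad k:=\frac{\sqrt3\,p}2=3.232\ldots,\\
R:=\frac{2k}{2+\delta}=2.850\ldots,\qquad a:=k-R=0.381\ldots
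\end{gathered}
\end{equation}
and define
\[
Z_c(X):=(z-ac^2,\sqrt2\,g)\in\R^2,\qquad \rho_c(X):=|Z_c(X)| .
\]
Let $\T:=\R^2/(10\mathbb Z)^2$. A field $X\in L^1(\T,\R^4)$ is \emph{admissible} if it is closed and has mean zero.

\begin{lemma}\label{la:null}
If $X$ is admissible and $Z_c(X)\in L^2$, then $X\in L^2$ and
\[
\int_\T (d^2+w^2)=\int_\T (z^2+g^2),\qquad\text{that is,}\qquad\int_\T D(X)=0 .
\]
\end{lemma}

\begin{proof}
At a frequency $(\xi,\tau)\neq0$ both $(\hat X_1,\hat X_2)$ and $(\hat X_3,\hat X_4)$ are complex multiples of $(\xi,-\tau)$. Hence $\hat X_2\overline{\hat X_3}=\hat X_1\overline{\hat X_4}$, and taking real parts gives $|\hat z|^2-|\hat d|^2=|\hat w|^2-|\hat g|^2$. At frequency zero all coefficients vanish. Now apply Plancherel's theorem.
\end{proof}

The next proposition is the version of the decomposition of \cite{BS73,OSS} that we need.

\begin{proposition}\label{pr:obstacle}
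Let $c>0$ and let $X\in L^{6/5}(\T,\R^4)$ be admissible. Then there are an admissible field $X'\in L^2$ and a measurable set $F\subset\T$ such that
\begin{enumerate}
\item $X'=X$ a.e.\ outside $F$;
\item $\rho_c(X')\le Rc^2$ a.e., with equality a.e.\ in $F$;
\item $Rc^2|F|\le\int_F\rho_c(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $Z:=Z_c(X)\in L^{6/5}$ and $L:=\partial_t^2+c^2\partial_x^2$. On $H^1(\T,\R^2)\subset L^6$ consider the continuous convex functional
\[
\varphi\mapsto\int_\T\Big(\tfrac12|\varphi_t|^2+\tfrac{c^2}2|\varphi_x|^2+Rc^2|\varphi|-Z\cdot\varphi\Big).
\]
The mean of $Z$ is $(-ac^2,0)$. So the Sobolev--Poincar\'e inequality gives
\[
\int_\T Z\cdot\varphi\le C(Z)\|\nabla\varphi\|_{L^2}+ac^2\|\varphi\|_{L^1}.
\]
Since $a<R$, the functional is coercive and has a minimizer $\varphi=(\varphi^1,\varphi^2)$. Let $F:=\{\varphi\neq0\}$. The optimality condition provides a field $Z'$ with
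\begin{equation}\label{eq:EL}
-L\varphi=Z-Z',\qquad |Z'|\le Rc^2,\qquad Z'=Rc^2\frac{\varphi}{|\varphi|}\ \text{ in }F .
\end{equation}
By elliptic regularity $\varphi\in W^{2,6/5}$, and hence $\nabla^2\varphi=0$ a.e.\ outside $F$. Set
\[
X':=X+2\big(-\varphi^1_{xt},\,\varphi^1_{tt},\,c^2\varphi^1_{xx},\,-c^2\varphi^1_{xt}\big)
+\sqrt2\,c\,\big(-\varphi^2_{xx},\,\varphi^2_{xt},\,-\varphi^2_{xt},\,\varphi^2_{tt}\big).
\]
This field is admissible and satisfies (1). The first correction adds $L\varphi^1$ to $z$ and leaves $g$ unchanged. The second adds $L\varphi^2$ to $\sqrt2 g$ and leaves $z$ unchanged. Thus $Z_c(X')=Z'$. This gives (2), and $X'\in L^2$ by Lemma~\ref{la:null}.

For (3), test \eqref{eq:EL} with $\varphi/\sqrt{|\varphi|^2+\eps^2}$. This is the gradient of a convex function evaluated at $\varphi$, so the left-hand side gives a nonnegative number. Letting $\eps\to0$ we find
\[
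Rc^2|F|=\int_FZ'\cdot\frac\varphi{|\varphi|}\le\int_FZ\cdot\frac\varphi{|\varphi|}\le\int_F|Z| .\qedhere
\]
\end{proof}

\section{Construction of a monotone quantity}\label{s:monotone}

Write $y:=kc^2-z$. We define four functions on $\R^4$:
\begin{align*}
P_c&:=p\big(D+c^2z-\tfrac34c^4\big), &
\Phi_c&:=P_c+Rc^2(\rho_c-z+ac^2),\\
\Theta_c&:=P_c+\tfrac12y^2+g^2, &
\Gamma&:=\max\Big\{0,\ \sup_{c>0}\Phi_c\Big\}.
\end{align*}
The function $\Phi_c$ is a null Lagrangian plus a multiple of $\rho_c$, so a truncation at height $c$ does not increase its integral. We will use it where a point is truncated for the first time. From then on we follow the point with $\Theta_c$, which behaves well when $c$ is lowered. To measure the deviation of $K(v)+E$ from $K(v)$ we use
\[
e(v,E):=|v|^3|E_1|+v^2\big(|E_2|+|E_3|\big)+|v||E_4|+[E]^4 .
\]

\begin{proposition}\label{pr:monotone}
For all $c>0$, $v\in\R$ and $X,E\in\R^4$ the following hold.
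\begin{enumerate}
\item $\Phi_c(X)\le\Theta_c(X)$, with equality if $\rho_c(X)=Rc^2$.
\item $\Theta_c(X)\ge pD(X)+\frac p2c^4$.
\item If $\rho_c(X)\le Rc^2$, then $\Theta_c(X)\lesssim c^4$ and $\partial_c\big(c^{-\delta}\Theta_c(X)\big)\ge0$.
\item $pD(X)\le\Gamma(X)$, and
\[
\Gamma(K(v)+E)+\big|D(K(v)+E)+v^4/12\big|\lesssim e(v,E).
\]
\end{enumerate}
\end{proposition}

We deduce this from two computations. The value of $p$ is dictated by the first.

\begin{lemma}\label{la:identities}
We have
\begin{gather}
\Theta_c=\Phi_c+\tfrac12(Rc^2-\rho_c)^2,\label{eq:id1}\\
c^{1+\delta}\partial_c\big(c^{-\delta}\Theta_c\big)=d^2+(w-g)^2+\big(1+\tfrac\delta2\big)\big(R^2c^4-\rho_c^2\big).\label{eq:id2}
\end{gather}
\end{lemma}

\begin{proof}
Since $z-ac^2=Rc^2-y$,
\begin{equation}\label{eq:rho}
R^2c^4-\rho_c^2=2Rc^2y-y^2-2g^2 .
\end{equation}
Hence
\[
\Theta_c-\Phi_c=\tfrac12y^2+g^2-Rc^2(\rho_c-Rc^2+y)=\tfrac12(\rho_c^2+R^2c^4)-Rc^2\rho_c,
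\]
which is \eqref{eq:id1}.

By \eqref{eq:const} we have $p\delta=1$, $p(2-\delta)=2k$ and $\frac34p(4-\delta)=k^2$. Together with \eqref{eq:D} this gives
\[
c^{1+\delta}\partial_c\big(c^{-\delta}P_c\big)=-\big(D-2kc^2z+k^2c^4\big)=d^2+w^2-y^2-g^2 .
\]
For fixed $X$ we have $c\,\partial_cy=2kc^2$ and $c\,\partial_cg=-w$. So the left-hand side of \eqref{eq:id2} equals
\begin{multline*}
d^2+w^2-y^2-g^2-\delta\big(\tfrac12y^2+g^2\big)+2kc^2y-2gw\\
=d^2+(w-g)^2+2kc^2y-\big(1+\tfrac\delta2\big)(y^2+2g^2).
\end{multline*}
It remains to use $2k=(2+\delta)R$ and \eqref{eq:rho}.
\end{proof}

\begin{lemma}\label{la:sign}
We have $\Phi_c(K(v))\le0$ for all $c>0$ and $v\in\R$, with equality only if $v^2=3c^2$.
\end{lemma}

\begin{proof}
Because of the homogeneity
\begin{equation}\label{eq:hom}
\Phi_c(X)=c^4\,\Phi_1\big(X_1/c,\,X_2/c^2,\,X_3/c^2,\,X_4/c^3\big)
\end{equation}
we may assume $c=1$. Put
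\[
s:=v^2,\qquad\sigma:=\frac{12R}p=\frac{12\sqrt3}{4-\sqrt3},\qquad\zeta:=\frac s2-a,\qquad S:=\frac{(s-3)^2}\sigma .
\]
At $K(v)$ we have $P_1=-\frac p{12}(s-3)^2=-RS$ and $\rho_1^2=\zeta^2+\frac1{18}s(s-3)^2$. Therefore $\Phi_1(K(v))=R(\rho_1-\zeta-S)$, and
\[
(\zeta+S)^2-\rho_1^2=\frac{(s-3)^2}{\sigma^2}\,f(s),\qquad f(s):=(s-3)^2+\sigma(s-2a)-\frac{\sigma^2}{18}s .
\]
From $9.16<\sigma<9.17$ and $a<0.39$ we get $6-\sigma+\sigma^2/18<2$ and $9-2a\sigma>1$. Thus
\[
f(s)=s^2-\Big(6-\sigma+\frac{\sigma^2}{18}\Big)s+9-2a\sigma>(s-1)^2\ge0 .
\]
Moreover $2\sigma(\zeta+S)\ge f(s)>0$. Hence $\rho_1\le\zeta+S$, with equality only for $s=3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:monotone}]
Part (1) is \eqref{eq:id1}. For (2), note that
\[
\Theta_c-pD=p\big(k-\tfrac34\big)c^4-pc^2y+\tfrac12y^2+g^2\ge p\big(k-\tfrac34-\tfrac p2\big)c^4
\]
and $k-\frac34-\frac p2=0.616\ldots$ If $\rho_c\le Rc^2$, then $|z|+|g|\lesssim c^2$. So (3) follows from \eqref{eq:D} and \eqref{eq:id2}.

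We turn to (4). Since $\Phi_c(X)\to pD(X)$ as $c\to0$, we have $pD\le\Gamma$. Let $X=K(v)+E$. Expanding $D$ gives $|D(X)+v^4/12|\lesssim e(v,E)$. By Lemma~\ref{la:sign}, $\Phi_1(0)<0$. By continuity and \eqref{eq:hom} there is an absolute constant $C$ such that $\Phi_c(X)\le0$ whenever $c\ge C[X]$. In the remaining case $c\lesssim|v|+[E]$, and Lemma~\ref{la:sign} yields
\begin{align*}
\Phi_c(X)&\le\Phi_c(X)-\Phi_c(K(v))\\
&\lesssim e(v,E)+c^3|E_1|+c^2\big(|E_2|+|E_3|\big)+c|E_4|\lesssim e(v,E).\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{s:proof}

Write $D^\pm=\max\{\pm D,0\}$. A smooth admissible field satisfies $p\int D^-=p\int D^+\le\int\Gamma$. The core of the proof is that the resulting inequality remains true when $D(X)$ is not known to be integrable.

\begin{proposition}\label{pr:key}
Let $X$ be admissible, and assume that $\lambda^p|\{[X]>\lambda\}|\to0$ as $\lambda\to\infty$. Then
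\[
p\int_\T D(X)^-\le\int_\T\Gamma(X).
\]
\end{proposition}

\begin{proof}
We may assume that the right-hand side is finite. Since $18/5<p$ we have $[X]\in L^{18/5}$, and so $X\in L^{6/5}$.

Fix $0<c_-<c_+$ and $N\in\mathbb N$, and let $c_i:=c_-+\frac iN(c_+-c_-)$. Put $X^{N+1}:=X$. For $i=N,N-1,\dots,0$ apply Proposition~\ref{pr:obstacle} to $X^{i+1}$ with $c=c_i$, and call the resulting field and set $X^i$ and $F_i$. Define
\[
U_i:=F_i\cup\dots\cup F_N,\qquad I_i:=c_i^{-\delta}\int_{U_i}\Theta_{c_i}(X^i).
\]
Then $X^i=X$ outside $U_i$. Since $\rho_{c_i}(X^i)\le Rc_i^2$, Lemma~\ref{la:null} gives
\begin{equation}\label{eq:L2}
\|X^i\|_{L^2}\le C(c_-,c_+)\qquad\text{for }0\le i\le N,
\end{equation}
with a constant independent of $N$.

\emph{Step 1: the top level.} Let $c=c_+$. We have
\[
\rho_c(X)\le ac^2+c[X]+[X]^2+c^{-1}[X]^3 .
\]
This is at most $(a+1)c^2$ where $[X]\le c/4$, and it is $\lesssim c^{-1}[X]^3$ elsewhere. As $R>a+1$, Proposition~\ref{pr:obstacle}(3) gives $|F_N|\lesssim c^{-3}\int_{\{[X]>c/4\}}[X]^3$. By Proposition~\ref{pr:monotone}(3) and $4-\delta=p$,
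\begin{equation}\label{eq:top}
I_N\lesssim c_+^p|F_N|\lesssim c_+^{p-3}\int_{\{[X]>c_+/4\}}[X]^3=:\omega(c_+).
\end{equation}
Since $p>3$, the assumption on $X$ and the layer cake formula show that $\omega(c_+)\to0$ as $c_+\to\infty$.

\emph{Step 2: lowering the level.} Let $i<N$ and $c=c_i$. The function $\Phi_c-Rc^2\rho_c$ is the sum of $pD$ and an affine function. By Lemma~\ref{la:null} it has the same integral over $\T$ for $X^i$ as for $X^{i+1}$. The two fields agree outside $F_i$, so the integrals over $F_i$ agree as well. With Proposition~\ref{pr:obstacle}(2),(3) and Proposition~\ref{pr:monotone}(1) we obtain
\[
\int_{F_i}\Theta_c(X^i)=\int_{F_i}\Phi_c(X^i)\le\int_{F_i}\Phi_c(X^{i+1}).
\]
The set $U_i$ consists of three parts.
\begin{itemize}
\item In $F_i\setminus U_{i+1}$ we have $X^{i+1}=X$, so $\Phi_c(X^{i+1})\le\Gamma(X)$.
\item In $F_i\cap U_{i+1}$ we use $\Phi_c(X^{i+1})\le\Theta_c(X^{i+1})$.
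\item In $U_{i+1}\setminus F_i$ we have $X^i=X^{i+1}$.
\end{itemize}
Since $\Gamma\ge0$ and $\delta>0$, it follows that
\[
I_i\le c_-^{-\delta}\int_{U_i\setminus U_{i+1}}\Gamma(X)+\int_{U_{i+1}}c_i^{-\delta}\Theta_{c_i}(X^{i+1}).
\]
By Proposition~\ref{pr:monotone}(3), the function $c\mapsto c^{-\delta}\Theta_c(X^{i+1})$ has a nonnegative derivative at $c=c_{i+1}$, almost everywhere in $\T$. Its second derivative on $[c_-,c_+]$ is bounded by $C(c_-,c_+)(1+|X^{i+1}|^2)$. Taylor's formula and \eqref{eq:L2} therefore give
\begin{equation}\label{eq:step}
I_i\le c_-^{-\delta}\int_{U_i\setminus U_{i+1}}\Gamma(X)+I_{i+1}+\frac{C(c_-,c_+)}{N^2}.
\end{equation}

\emph{Step 3: the bottom level.} Summing \eqref{eq:step} and using \eqref{eq:top}, we get
\[
\int_{U_0}\Theta_{c_-}(X^0)\le\int_{U_0}\Gamma(X)+Cc_-^{\delta}\,\omega(c_+)+\frac{C(c_-,c_+)}N .
\]
On the other hand $\int_{U_0}D(X^0)=-\int_{\T\setminus U_0}D(X)$ by Lemma~\ref{la:null}. So Proposition~\ref{pr:monotone}(2),(4) gives
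\[
\int_{U_0}\Theta_{c_-}(X^0)\ge\int_{\T\setminus U_0}\big(pD(X)^--\Gamma(X)\big)+\frac p2c_-^4|U_0| .
\]
Combining the two estimates,
\[
p\int_\T\min\Big\{D(X)^-,\frac{c_-^4}2\Big\}\le\int_\T\Gamma(X)+Cc_-^\delta\,\omega(c_+)+\frac{C(c_-,c_+)}N .
\]
Let $N\to\infty$, then $c_+\to\infty$, and finally $c_-\to\infty$.
\end{proof}

To apply Proposition~\ref{pr:key} we must remove the energy production and localize, while staying close to the curve $K(\R)$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By translating and dilating $(x,t)$, it suffices to show that $u\in L^4_{loc}(Q_1)$ whenever $Q_2\Subset\Omega$, where $Q_r:=(-r,r)^2$. Note that $u\in L^{18/5}(Q_2)$.

\emph{Step 1: removing the measure.} Let $\mu$ be the restriction of $(u^2/2)_t+(u^3/3)_x$ to $Q_2$. It is a finite measure. Let $\psi$ be its space-time convolution with the heat kernel, so that $\psi_t-\psi_{xx}=\mu$. The heat kernel belongs to $L^r_{loc}(\R^2)$ for $r<3$, and its $x$-derivative does for $r<3/2$. Hence
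\[
\psi\in L^{9/4}(Q_2),\qquad\psi_x\in L^{18/13}(Q_2).
\]
We have $(u^2/2-\psi)_t+(u^3/3+\psi_x)_x=0$ in $Q_2$. So there are potentials $h,H$ on $Q_2$ with
\[
h_x=u,\quad h_t=-\frac{u^2}2,\qquad H_x=\frac{u^2}2-\psi,\quad H_t=-\frac{u^3}3-\psi_x .
\]
By Sobolev's embedding, $h\in W^{1,9/5}\subset L^{18}$ and $H\in W^{1,6/5}\subset L^3$.

\emph{Step 2: localization.} Choose $b\in C^\infty(\R^2)$ with $0\le b\le1$ and $\{b>0\}=Q_1$. Put
\[
\xi(x,t):=\int_{-1}^xb(x',t)\,dx',\qquad\Lambda(x,t):=(\xi(x,t),t).
\]
Then $\Lambda$ is a diffeomorphism from $Q_1$ onto an open subset of $Q_2$, with Jacobian $b$. In $Q_1$ define
\[
Y_1:=\frac{(b^2h)_x}b,\quad Y_2:=\xi_tY_1-(b^2h)_t,\quad Y_3:=\frac{(b^3H)_x}b,\quad Y_4:=\xi_tY_3-(b^3H)_t .
\]
Then $Y=K(bu)+E$, where
\begin{align*}
E_1&=2b_xh\in L^6,&E_2&=\xi_tY_1-2bb_th\in L^{9/4},\\
E_3&=3bb_xH-b^2\psi\in L^{9/4},&E_4&=\xi_tY_3-3b^2b_tH+b^3\psi_x\in L^{18/13}.
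\end{align*}
Here we used $Y_1\in L^{18/5}$ and $Y_3\in L^{9/5}$. In particular $[E]\in L^4$. The exponents $6$, $9/4$, $18/13$ are dual to those of $|u|^3\in L^{6/5}$, $u^2\in L^{9/5}$, $u\in L^{18/5}$. Therefore
\begin{equation}\label{eq:error}
e(bu,E)\in L^1(Q_1).
\end{equation}

Let $X:=Y\circ\Lambda^{-1}$ in $\Lambda(Q_1)$ and $X:=0$ elsewhere. For $\chi\in C^\infty(\R^2)$ and $\tilde\chi:=\chi\circ\Lambda$, a change of variables gives
\[
\int\big(X_1\chi_t+X_2\chi_\xi\big)\,d\xi\,dt=\int\big((b^2h)_x\tilde\chi_t-(b^2h)_t\tilde\chi_x\big)\,dx\,dt=0,
\]
because $b^2h\in W^{1,1}(\R^2)$ has compact support. The same holds for $(X_3,X_4)$, with $b^3H$ in place of $b^2h$. So $X$ is closed, and the choices $\chi=t$ and $\chi=\xi$ show that $\int X=0$. Thus $X$ defines an admissible field on $\T$.

\emph{Step 3: conclusion.} We have $[Y]\lesssim|u|+[E]$, $[E]\in L^4$ and $b\le1$. Hence \eqref{eq:tail} implies $\lambda^p|\{[X]>\lambda\}|\to0$. By Proposition~\ref{pr:key}, Proposition~\ref{pr:monotone}(4) and \eqref{eq:error},
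\[
\frac1{12}\int_{Q_1}b^5u^4\le\int_\T D(X)^-+C\int_{Q_1}e(bu,E)\lesssim\int_{Q_1}e(bu,E)<\infty .
\]
So $u\in L^4_{loc}(Q_1)$. Finally, a nonpositive distribution is a Radon measure, so the last assertion follows from Theorem~\ref{th:dow}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:cauchy}]
We have $u\in L^\infty+L^{18/5}$ on the strip. Let $h$ be a potential with $h_x=u$ and $h_t=-u^2/2$. Consider a rectangle in the strip of width $r\le1$ and height $r^2$. By the inequalities of Poincar\'e and H\"older, the mean oscillation of $h$ on it is at most
\[
C\big(r\cdot r^{-5/6}+r^2\cdot r^{-5/3}\big)\le 2Cr^{1/6},
\]
with $C$ independent of the rectangle. By Campanato's criterion, $h$ is uniformly continuous on $\R\times[0,T]$. The initial condition says that $h(\cdot,0)$ is a primitive of $u_0$. By Theorems~\ref{th:main} and~\ref{th:dow}, $h$ is a viscosity solution of $h_t+h_x^2/2=0$. Uniformly continuous viscosity solutions of this Cauchy problem are unique \cite{I84}. So $h$ is given by the Hopf--Lax formula, and $u=h_x$ is Kruzhkov's solution.
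\end{proof}

\section{Construction of a staircase laminate}\label{s:laminate}

From now on we work in the hyperplane $\{X_2=X_3\}$, whose points we write as
\[
\mom{m_1,m_2,m_3}:=(m_1,\,m_2/2,\,m_2/2,\,m_3/3).
\]
The set $\U:=\{m_2>m_1^2\}$ is convex and relatively open, and $K(v)=\mom{v,v^2,v^3}$ lies on its boundary. For any scalar function $\varphi$ the field
\[
\mathcal H\varphi:=(\varphi_{xx},-\varphi_{xt},-\varphi_{xt},\varphi_{tt})
\]
is closed. This identifies the hyperplane with the symmetric $2\times2$ matrices, and $D$ with $-\det$.

\begin{definition}
A point $Y$ \emph{splits} into $Y'\ne Y''$, with weights $\theta,1-\theta\in(0,1)$, if $Y=\theta Y'+(1-\theta)Y''$ and $D(Y'-Y'')=0$. A \emph{splitting tree} is an infinite binary tree with labels in $\U$ in which the label of each node splits into the labels of its children. The weights define a probability $\mathbb P$ on the branches. We write $Y^n$ for the label at depth $n$.
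\end{definition}

Thus $(Y^n)$ is a martingale, and the law of $Y^n$ is a laminate of finite order.

\begin{proposition}\label{pr:tree}
Every $Y\in\U$ is the root of a splitting tree in which $Y^n$ converges almost surely to a point of $K(\R)$, and
\begin{equation}\label{eq:treetail}
\mathbb P\Big(\sup_n\,[Y^n]>\lambda\Big)\le\kappa(Y)\lambda^{-p}\qquad\text{for all }\lambda>0 .
\end{equation}
The function $\kappa$ is bounded on compact subsets of $\U$.
\end{proposition}

We use the symmetries $v\mapsto\beta+sv$, $s\neq0$. They act by the affine maps
\[
G_{\beta,s}\mom{m_1,m_2,m_3}:=\mom{\beta+sm_1,\ \beta^2+2\beta sm_1+s^2m_2,\ \beta^3+3\beta^2sm_1+3\beta s^2m_2+s^3m_3}.
\]
These maps preserve $\U$ and send $K(v)$ to $K(\beta+sv)$. They also preserve splittings, since $D(G_{\beta,s}Y'-G_{\beta,s}Y'')=s^4D(Y'-Y'')$. The staircase starts at
\[
A:=\mom{0,\alpha,0},\qquad\alpha:=1+\frac2{\sqrt3}=\frac p{\sqrt3}.
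\]
The value of $\alpha$ is chosen so that
\begin{equation}\label{eq:conn}
K(\pm1)-A=\mom{\pm1,-2/\sqrt3,\pm1},\qquad D(K(\pm1)-A)=0 .
\end{equation}
As in \cite{AFS08,CT,S24}, we take steps of relative size $1/i$ and read off the exponent from a first order expansion of the weights.

\begin{lemma}\label{la:stair}
There is an $i_0$ such that for every $i\ge i_0$ the point $A$ splits into $K(1)$, with weight $1/i$, and a point $B_i\in\U$. In turn $B_i$ splits into $K(\beta_i-s_i)$, with weight $\theta_i$, and $G_{\beta_i,s_i}A$. Here
\[
\theta_i=\frac1i+O(i^{-2}),\qquad\beta_i=O(i^{-2}),\qquad s_i=1+\frac2{p\,i}+O(i^{-2}).
\]
\end{lemma}

\begin{proof}
The first splitting holds with $B_i:=A+(A-K(1))/(i-1)$. Consider
\[
\Psi(\theta,\beta,s):=G_{\beta,s}\big((1-\theta)A+\theta K(-1)\big).
\]
At $(0,0,1)$ it equals $A$, and its derivatives there are
\[
\partial_\theta\Psi=\mom{-1,-2/\sqrt3,-1},\qquad\partial_\beta\Psi=\mom{1,0,3\alpha},\qquad\partial_s\Psi=\mom{0,2\alpha,0}.
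\]
They are linearly independent, and $A-K(1)=\partial_\theta\Psi+\frac2p\partial_s\Psi$. By the inverse function theorem, $B_i=\Psi(\theta_i,\beta_i,s_i)$ for large $i$, with the stated expansions. By \eqref{eq:conn} this is the second splitting.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:tree}]
At first we allow a branch to end at a point of $K(\R)$.

Let $Y=A$. Set $G^{i_0}:=\mathrm{id}$ and $G^{i+1}:=G^i\circ G_{\beta_i,s_i}$. In step $i\ge i_0$ we split $G^iA$ by the image under $G^i$ of the two splittings in Lemma~\ref{la:stair}. A branch then either ends in $K(\R)$ or arrives at $G^{i+1}A$. We have $G^i=G_{\bar\beta_i,\bar s_i}$, where
\[
\bar s_i=\prod_{j=i_0}^{i-1}s_j\lesssim i^{2/p},\qquad|\bar\beta_i|\le\sum_{j=i_0}^{i-1}\bar s_j|\beta_j|\lesssim1 .
\]
So $[\,\cdot\,]\lesssim i^{2/p}$ on both segments used in step $i$. The probability of reaching step $i$ is
\[
\prod_{j=i_0}^{i-1}\Big(1-\frac1j\Big)(1-\theta_j)\lesssim i^{-2}.
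\]
Hence almost every branch ends, and \eqref{eq:treetail} holds.

Now let $Y\in\U$ be arbitrary. A suitable $G_{\beta,s}$ maps $Y=\mom{m_1,m_2,m_3}$ to $\mom{0,1,\gamma(Y)}$, where
\[
\gamma(Y):=\frac{|m_3-3m_1m_2+2m_1^3|}{(m_2-m_1^2)^{3/2}}.
\]
For $A_\theta:=(1-\theta)A+\theta K(1)$ with $0\le\theta<1$ we compute
\[
\gamma(A_\theta)=\frac{\theta(3\alpha-1+2\theta)}{(1-\theta)^{1/2}(\alpha+\theta)^{3/2}}.
\]
This vanishes at $\theta=0$ and tends to $\infty$ as $\theta\to1$. So $Y=G_{\beta,s}A_\theta$ for some $\beta,s,\theta$. If $Y$ stays in a compact subset of $\U$, then $\theta$ stays away from $1$, and $\beta,s$ stay bounded. If $\theta>0$, split $Y$ into $K(\beta+s)$ and $G_{\beta,s}A$. From $G_{\beta,s}A$ continue with the image of the tree of $A$. Since $[G_{\beta,s}X]\lesssim|\beta|+|s|[X]$, we get \eqref{eq:treetail} with a locally bounded $\kappa$.

It remains to remove the labels in $K(\R)$. Suppose that a label $W$ splits into $K(v)$, with weight $\theta$, and $W'\in\U$. The points $W_j:=K(v)+2^{-j}(W-K(v))$, $j\ge0$, lie in $\U$. Split each $W_j$ into $W_{j+1}$ and $W'$, and continue from $W'$ as before. By the martingale property, a branch through $W$ reaches $W'$ with probability $1-\theta$. Otherwise it converges to $K(v)$. The new labels lie on the old segments, so the estimates above remain valid.
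\end{proof}

\section{Proof of Theorem~\ref{th:sharp}}\label{s:sharp}

A single splitting is realized by a standard construction, compare \cite[Chapter 3]{Ki03} and \cite[Section 2]{AFS08}. We include the argument.

\begin{lemma}\label{la:wiggle}
Let $Y$ split into $Y',Y''\in\U$ with weights $\theta,1-\theta$. Then there is a compact set $\mathcal C\subset\U$ with the following property. For every bounded open $O\subset\R^2$ and every $\eps>0$ there are a field $X:O\to\mathcal C$ and disjoint open sets $O_1,O_2,\ldots\subset O$, covering $O$ up to a null set, such that
\begin{itemize}
\item $(X-Y)1_O$ is closed in $\R^2$, and $X$ is constant on each $O_j$;
\item $X=Y'$ on $O_1$ and $X=Y''$ on $O_2$;
\item $|O_1|\le\theta|O|$, $|O_2|\le(1-\theta)|O|$ and $\sum_{j\ge3}|O_j|\le\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal C\subset\U$ be a compact neighborhood of the segment from $Y'$ to $Y''$. Write $Y'-Y''=\pm(n_1^2,-n_1n_2,-n_1n_2,n_2^2)$. Let $f\in C^{1,1}(\R)$ be $1$-periodic, with $f''=1-\theta$ on $(0,\theta)$ and $f''=-\theta$ on $(\theta,1)$. Take $\eta\in C_c^\infty(O,[0,1])$ equal to $1$ on a finite union $O'$ of squares which almost fills $O$, and put
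\[
\varphi:=\pm N^{-2}\eta\,f\big(N(n_1x+n_2t)\big).
\]
For large $N$ the field $Y+\mathcal H\varphi$ is uniformly close to the segment. On $O'$ it takes only the values $Y'$ and $Y''$, in proportions which tend to $\theta$ and $1-\theta$. This gives $O_1$ and $O_2$, after cutting off small pieces along a line if necessary.

On the rest of $O$ the function $\varphi$ is smooth off finitely many lines, and we make it piecewise quadratic. Cover half of the measure of this open set by finitely many small disjoint balls. In each ball replace $\varphi$ by $\varphi+\chi(\pi-\varphi)$. Here $\pi$ is the second order Taylor polynomial at the center, and $\chi$ is a standard cutoff equal to $1$ on the concentric ball of half the radius. Then $\mathcal H\varphi$ becomes constant on the smaller balls. It changes uniformly by as little as we like if the radii are small. Repeat this outside the closed smaller balls, with summable changes. The uniform limit of the fields $Y+\mathcal H\varphi$ is the required $X$.
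\end{proof}

Next we realize a whole tree. Following \cite{KMSX}, we restart the construction on the error sets.

\begin{lemma}\label{la:cell}
For every open square $O$ there is a function $u:O\to\R$ such that $(K(u)-A)1_O$ is closed in $\R^2$ and $|\{|u|>\lambda\}|\lesssim|O|\lambda^{-p}$ for all $\lambda>0$. Moreover $u\notin L^4(O)$.
\end{lemma}

\begin{proof}
We define fields $X^n$ on $O$ inductively. Up to a null set, $O$ will be a countable union of disjoint open cells. Each cell carries a node of a tree from Proposition~\ref{pr:tree}, and $X^n$ equals the label of that node on the cell. We start with $X^0=A$ and the root of the tree of $A$.

To pass to $X^{n+1}$, apply Lemma~\ref{la:wiggle} in each cell to the splitting of its node. The sets $O_1$ and $O_2$ receive the two children. Every other set $O_*$, with value $Y_*$, receives the root of a new copy of the tree of $Y_*$. The compact set in Lemma~\ref{la:wiggle} does not depend on $\eps$. So we can choose $\eps$ in each cell so small that the new roots of this stage satisfy
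\begin{equation}\label{eq:restart}
\sum\big(1+\kappa(Y_*)\big)|O_*|\le2^{-n}|O| .
\end{equation}

If a tree is started on a cell $O_*$, then the cell of any of its nodes has measure at most $|O_*|$ times the probability of that node. Summing \eqref{eq:treetail} over all trees and using \eqref{eq:restart}, we get
\[
\Big|\Big\{\sup_n\,[X^n]>\lambda\Big\}\Big|\lesssim|O|\lambda^{-p}.
\]
As $p>3$, this implies $\sup_n|X^n|\in L^1(O)$. In particular the countable sums defining $X^n$ converge in $L^1$, and $(X^n-A)1_O$ is closed. By \eqref{eq:restart} and the Borel--Cantelli lemma, almost every point eventually follows a branch of a single tree. The distribution of these branches is dominated by $|O_*|\,\mathbb P$. So $X^n$ converges a.e.\ to a field of the form $K(u)$. By dominated convergence $(K(u)-A)1_O$ is closed, and the bound on $|\{|u|>\lambda\}|$ follows.

Suppose that $u\in L^4(O)$. The field $W:=(K(u)-A)1_O$ is closed and compactly supported, with $W_1\in L^4$, $W_2,W_3\in L^2$ and $W_4\in L^{4/3}$. Thus $\int W=0$. Mollifying and arguing as in Lemma~\ref{la:null}, we also get $\int D(W)=0$. Hence
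\[
-\frac1{12}\int_Ou^4=\int_OD(A+W)=|O|\,D(A)>0,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
In $\R\times(0,T)$ let
\[
\bar X:=\begin{cases}K(1)&\text{if }x<-t/\sqrt3,\\ A&\text{if }|x|<t/\sqrt3,\\ K(-1)&\text{if }x>t/\sqrt3 .\end{cases}
\]
By \eqref{eq:conn}, $K(\pm1)-A=(\pm1,-1/\sqrt3,-1/\sqrt3,\pm1/3)$. So both Rankine--Hugoniot conditions hold on both lines. Thus $\bar X$ is closed, with initial values given by $K(-\operatorname{sgn}x)$.

Up to a null set, decompose the triangle $\{|x|<t/\sqrt3,\ t<T\}$ into disjoint open squares which are compactly contained in it. Define $u$ in each square by Lemma~\ref{la:cell}, and put $u:=-\operatorname{sgn}x$ outside the triangle. Then $K(u)-\bar X$, extended by zero, is an $L^1$-convergent sum of fields which are closed in all of $\R^2$. So $u$ is a weak solution of \eqref{eq:burgers} with datum $-\operatorname{sgn}x$, and it has equality in \eqref{eq:energy}. By Lemma~\ref{la:cell}, $|\{|u|>\lambda\}|\lesssim T^2\lambda^{-p}$ for $\lambda\ge1$, and $u\notin L^4_{loc}$.
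\end{proof}

\begin{thebibliography}{99}

\bibitem{A26} A.~Agazzi, K.~Astala, R.~Ba\~nuelos, et al., \emph{Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform}, arXiv:2609.28311.

\bibitem{AFS08} K.~Astala, D.~Faraco, and L.~Sz\'ekelyhidi, Jr., \emph{Convex integration and the $L^p$ theory of elliptic equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 1--50.

\bibitem{BS73} H.~Brezis and W.~A.~Strauss, \emph{Semi-linear second-order elliptic equations in $L^1$}, J. Math. Soc. Japan 25 (1973), 565--590.

\bibitem{BSD} \emph{The Br\'ezis--Strauss decomposition and its applications}, preprint, arXiv:2612.06870.

\bibitem{CC} G.~Cao and G.-Q.~G.~Chen, \emph{Minimal entropy conditions for scalar conservation laws with general convex fluxes}, Quart. Appl. Math. 81 (2023); arXiv:2212.11430.

\bibitem{CT} M.~Colombo and R.~Tione, \emph{Non-classical solutions of the $p$-Laplace equation}, arXiv preprint, 2022.

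\bibitem{DOW04} C.~De Lellis, F.~Otto, and M.~Westdickenberg, \emph{Minimal entropy conditions for Burgers equation}, Quart. Appl. Math. 62 (2004), 687--700.

\bibitem{F03} D.~Faraco, \emph{Milton's conjecture on the regularity of solutions to isotropic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003), 889--909.

\bibitem{I84} H.~Ishii, \emph{Uniqueness of unbounded viscosity solution of Hamilton--Jacobi equations}, Indiana Univ. Math. J. 33 (1984), 721--748.

\bibitem{Ki03} B.~Kirchheim, \emph{Rigidity and geometry of microstructures}, Lecture Note 16, Max Planck Institute for Mathematics in the Sciences, Leipzig, 2003.

\bibitem{KMSX} B.~Kleiner, S.~M\"uller, L.~Sz\'ekelyhidi, Jr., and X.~Xie, \emph{Rigidity of Euclidean product structure: breakdown for low Sobolev exponents}, arXiv preprint, 2024.

\bibitem{KV19} S.~G.~Krupa and A.~F.~Vasseur, \emph{On uniqueness of solutions to conservation laws verifying a single entropy condition}, J. Hyperbolic Differ. Equ. 16 (2019), 157--191.

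\bibitem{K70} S.~N.~Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Mat. Sb. 81 (1970), 228--255.

\bibitem{OSS} Y.~Ouyang, D.~Spector, and C.~B.~Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$}, arXiv:2608.18068.

\bibitem{P94} E.~Yu.~Panov, \emph{Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy}, Math. Notes 55 (1994), 517--525.

\bibitem{S24} A.~Schikorra, \emph{Failure of $L^r$-Calder\'on--Zygmund estimates for the $p$-Laplace equation for small $r$}, arXiv preprint, 2024.

\bibitem{T79} L.~Tartar, \emph{Compensated compactness and applications to partial differential equations}, in: Nonlinear Analysis and Mechanics: Heriot--Watt Symposium IV, Pitman, 1979, 136--212.

\end{thebibliography}

\end{document}
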